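\documentclass[reqno,10pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Hyp}{\mathsf{Hyp}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\ff}{\mathcal{F}}

\title{Rational moduli spaces of hypersurfaces beyond the coprime case}
\author{Claude}
\date{Autonomous unpublished manuscript}

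\begin{document}

\begin{abstract}
We prove that the moduli space of complex hypersurfaces of degree $d$ in
$\PP^{n-1}$ is rational when $\gcd(d,n)=2$, $n$ is not divisible by $4$ and
$d\geq 92$. The bound on the degree does not depend on the dimension. In
suitable rational coordinates, the obstruction to writing the generic
hypersurface over its field of moduli is the generic conic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The classification of forms up to linear substitutions is the oldest subject
of invariant theory. Rings of invariants soon become too large to be described,
and one is led to a coarser question: can a general form of degree $d$ in $n$
variables be classified by algebraically independent rational invariants? In
geometric terms, one asks whether the moduli space $\Hyp_{d,n}$ of hypersurfaces
of degree $d$ in $\PP^{n-1}$ is a rational variety. We refer to \cite{Dol} and
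\cite{Bea} for surveys.\smallskip

For $n=2$ the answer is positive, by the work of Katsylo and Bogomolov
\cite{Kat83,Kat84,BK}. For $n=3$, results of Shepherd-Barron \cite{SB}, Katsylo
\cite{Kat89}, and B\"ohning, von Bothmer and Kr\"oker \cite{BvB,BvBK} give
rationality in all but fifteen degrees. For $n\geq4$ and $d\geq 3$, the list of
known cases in \cite{BvB} consists of cubic surfaces, and we have found no other
case in the literature. The authors of \cite{BvB} expect rationality when $d$ is
large compared with $n$. They raise the problem of obtaining results in arbitrary
dimension, and make no prediction when $d$ is small.\smallskip

The nature of the question depends on $\gcd(d,n)$. When $d$ and $n$ are coprime,
the generic hypersurface has an equation over its field of moduli. Otherwise it
only lives in a Severi--Brauer variety without rational points. In this article
we treat the first case of the second kind, in which the Brauer class is that of
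a conic, with a bound on $d$ that is independent of $n$.

\begin{maintheorem}
Let $n\geq 6$ and $d\geq 92$ be integers such that $n\equiv 2 \pmod 4$ and
$\gcd(d,n)=2$. Then $\Hyp_{d,n}$ is rational over $\CC$.
\end{maintheorem}

For instance, the moduli space of hypersurfaces of degree $128$ is rational in
every dimension divisible by $4$. So is the moduli space of fourfolds in $\PP^5$
of any degree $d\geq 92$ congruent to $\pm2$ modulo $6$.\medskip

The general plan is Shepherd-Barron's method of covariants \cite{SB} (see also
\cite[Sec.~3]{BvBK}). One looks for a covariant $c$ with values in a small
representation $W$, and for a linear space $\Lambda$ of forms such that $c$ is
affine and surjective on a general translate of $\Lambda$. Projecting from
$\Lambda$ then shows that the fibres of $c$ are rational. Two difficulties have to
be overcome.\smallskip

The first one is to find a covariant whose surjectivity can be checked for all
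$n$. We use a covariant of degree $n$ attached to Cayley's invariant of forms of
even degree. Its differential at a sum of $n+1$ powers is governed by the root
system $A_n$ and can be computed by hand
(Section~\ref{sec:differential}).\smallskip

The second one is arithmetic. In \cite{SB,BvB}, the space $\Lambda$ consists of
the multiples of a high power of a linear form. This linear form has to be chosen
rationally in terms of the moduli, which the Brauer class forbids in our
situation. One can however choose a pencil of linear forms, together with an action
of the Klein four-group on it. We therefore replace the power of a linear form by
a \emph{binary form $h$ which is symmetric under this group and whose last
transvectants with itself vanish}. The number of equations imposed on $h$ is $21$,
whatever $d$ and $n$ are, and this is the origin of the uniform bound
(Section~\ref{sec:binary}).\smallskip

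These ingredients are assembled in Section~\ref{sec:rationality}. The proof keeps
track of the Brauer class, and in Section~\ref{sec:definition} we obtain a normal
form for the analogue of the conic that Mestre attached to a generic binary form of
even degree \cite{Mes}.\bigskip

\noindent
{\bf Notation and convention.}
Varieties and groups are defined over $\CC$ unless another field is specified, and
$\sim$ denotes birational equivalence. Throughout, $d$ and $n$ satisfy the
hypotheses of the theorem. We let $V=\CC^n$ and $S=S^dV$, and we view elements of
$S^kV$ as forms of degree $k$ on $V^*$. We put
$$G=\GL(V)/\mu_d ,$$
so that the function field of $\Hyp_{d,n}$ is $\CC(S)^G$. For $p_1,\ldots,p_n\in V$,
the bracket $[p_1,\ldots,p_n]$ is their determinant.

\section{Fields of invariants and twisted varieties}

\subsection{Terminology}

Let $H$ be a linear algebraic group acting on an irreducible variety $X$. We write
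$X/H$ for any variety with function field $K=\CC(X)^H$. The action is
\emph{generically free} if the stabilizers are trivial on a dense open set. In this
case the generic fibre of $X\dashrightarrow X/H$ is an $H$-torsor over $K$, which
we denote by $\tau_X$.

A quasi-projective irreducible $H$-variety $Y$ can be twisted by an $H$-torsor
$\tau$ over $K$, and this gives a $K$-variety ${}^\tau Y$. We use the following
standard facts (see \cite{DR} and \cite{Ser}). Twisting preserves dominant and
birational equivariant maps. The twist of a linear representation is a $K$-vector
space. If $\tau$ is induced by a torsor $\tau'$ under a subgroup, then
${}^\tau Y\simeq{}^{\tau'}Y$. Finally, for $\tau=\tau_X$, the function field of
${}^\tau Y$ is $\CC(X\times Y)^H$, and its $K$-points are the equivariant rational
maps $X\dashrightarrow Y$.

An \emph{equivariant affine bundle} over $X$ is a torsor under an $H$-vector
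bundle, with a compatible action of $H$. The first lemma is a form of the no-name
lemma \cite{BK}.

\begin{lemma}\label{lem:noname}
Assume that $H$ acts generically freely on $X$, and let $E$ be an equivariant affine
bundle of rank $r$ over a dense invariant open subset of $X$. Then $\CC(E)^H$ is
purely transcendental of degree $r$ over $\CC(X)^H$.
\end{lemma}
\begin{proof}
By descent, the generic fibre of $E/H\dashrightarrow X/H$ is a torsor under a vector
space of dimension $r$ over $K$. Such a torsor is trivial.
\end{proof}

\begin{lemma}\label{lem:values}
Assume that $H$ acts generically freely on $X$ and that ${}^{\tau_X}Y$ is
$K$-unirational. For every non-empty open set $O\subset X\times Y$, there is an
equivariant rational map $X\dashrightarrow Y$ whose graph meets $O$.
\end{lemma}
\begin{proof}
The invariant open set $H\cdot O$ defines a non-empty open subset of ${}^{\tau_X}Y$,
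which contains a $K$-point because $K$ is infinite. The graph of the corresponding
map is invariant and meets $H\cdot O$, so it meets $O$.
\end{proof}

\subsection{Torsors under $G$}\label{sec:torsors}

Let $M=\CC^2$, with basis $x,y$, and write $V=M\oplus\cdots\oplus M$ with $n/2$
summands. When we regard $M$ as a subspace of $V$, we mean the first summand. The
group $\SL(M)$ acts diagonally on $V$. Since $d$ is even, its image $J$ in $G$ is
isomorphic to $\PGL_2$. Let $\widetilde\Gamma\subset\SL(M)$ be the quaternion group
generated by
\begin{equation}\label{eq:gamma}
(x,y)\mapsto(\sqrt{-1}\,x,\,-\sqrt{-1}\,y)\qquad\text{and}\qquad(x,y)\mapsto(y,-x).
\end{equation}
Its image $\Gamma\subset J$ is isomorphic to $(\ZZ/2\ZZ)^2$.

A $G$-torsor $\tau$ over a field $K\supset\CC$ induces a $\PGL(V)$-torsor, hence a
central simple $K$-algebra $A_\tau$ of degree $n$.

\begin{lemma}\label{lem:torsor}
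The algebra $A_\tau$ determines $\tau$ up to isomorphism, and $\tau$ is induced by a
$\Gamma$-torsor.
\end{lemma}
\begin{proof}
The central extension $1\to\mathbb G_m\to G\to\PGL(V)\to1$ is the push-out of
$1\to\mathbb G_m\to\GL(V)\to\PGL(V)\to1$ by $t\mapsto t^d$. Since
$H^1(K,\mathbb G_m)=0$, the map $H^1(K,G)\to H^1(K,\PGL(V))$ is injective. Its image
consists of the algebras whose Brauer class is killed by $d$.

The class of $A_\tau$ is also killed by $n$, hence by $2$. Its index is therefore a
power of $2$ dividing $n$, so it is at most $2$. Thus $A_\tau\simeq M_{n/2}(D)$ for
a quaternion algebra $D$, possibly split. The image of $H^1(K,\Gamma)$ in
$H^1(K,\PGL_2)$ consists of the symbols $(a,b)$, so it contains $D$. A
$\Gamma$-torsor with image $D$ induces a $G$-torsor with algebra $A_\tau$, which is
then isomorphic to $\tau$.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
For every $G$-torsor $\tau$ over $K\supset\CC$, the variety ${}^\tau(G/\Gamma)$ is
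$K$-unirational and the variety ${}^\tau(G/J)$ is $K$-rational.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:torsor} we may twist by a $\Gamma$-torsor. The dominant rational
map $\End(V)\dashrightarrow G/\Gamma$ is $\Gamma$-equivariant for the linear action
of $\Gamma$ on $\End(V)$ by conjugation. This proves the first assertion.

For the second one, write $g\in\GL(V)$ as a matrix of blocks
$g_1,\ldots,g_m\in\End(M)$, where $m=n^2/4$. The map
$$g\longmapsto\big((\det g_1)^{d/2},\ g_2g_1^{-1},\ \ldots,\ g_mg_1^{-1}\big)
\in\CC\oplus\End(M)^{m-1}$$
is dominant, and its general fibres are the cosets $g\cdot\mu_d\SL(M)$. So it induces
a birational map from $G/J$. This map is $J$-equivariant if $J$ acts trivially on
$\CC$ and by conjugation on $\End(M)$. The target is a linear representation, and we
are done.
\end{proof}

\subsection{An explicit level of stable rationality}

Stable rationality results of the following type go back to Schofield \cite{Sch} and
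Saltman \cite{Sal}. We include a proof, because we need a bound on the number of
variables to be adjoined.

\begin{proposition}\label{prop:stable}
Let $B$ be the total space of a $G$-vector bundle over a dense invariant open subset
$W^\circ$ of a linear representation of $G$. Assume that $G$ acts generically freely
on $B$. Then the purely transcendental extension of degree $n^2+3$ of $\CC(B)^G$ is a
rational function field $\CC(t_1,t_2,\ldots)$. The variables can be chosen so that
$A_{\tau_B}$ becomes Brauer equivalent to the symbol $(t_1,t_2)$.
\end{proposition}
\begin{proof}
Let $R$ be the space of pairs $(a,b)$ of traceless endomorphisms of $M$. A general
pair generates $\End(M)$, so $J$ acts generically freely on $R$. It is classical that
$\CC(R)^J$ is freely generated by the scalars $a^2$, $b^2$ and $ab+ba$. Since
$(ab-ba)^2=(ab+ba)^2-4a^2b^2$, it is also freely generated by
$$t_1=a^2,\qquad t_2=(ab-ba)^2,\qquad t_3=ab+ba.$$
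The quaternion algebra attached to $\tau_R$ is the algebra of equivariant rational
maps $R\dashrightarrow\End(M)$. It contains the anticommuting elements $a$ and
$ab-ba$, so it is $(t_1,t_2)$.

Let $U=G\times^JR$. This is a generically free $G$-variety with
$\CC(U)^G=\CC(t_1,t_2,t_3)$, and a vector bundle of rank $6$ over $G/J$. We compute
$K'=\CC(B\times U)^G$ in two ways. From the maps $B\times U\to B\times G/J\to B$ and
Lemmas~\ref{lem:noname} and~\ref{lem:homogeneous}, the field $K'$ is purely
transcendental over $\CC(B)^G$, of degree $6+(n^2-3)$. From the maps
$B\times U\to W^\circ\times U\to U$ and Lemma~\ref{lem:noname}, it is purely
transcendental over $\CC(t_1,t_2,t_3)$. Finally, $\tau_B$ and $\tau_U$ both become
isomorphic to $\tau_{B\times U}$ over $K'$.
\end{proof}

\section{A covariant of forms of even degree}

\subsection{Definition}

The contraction $S^2V\otimes S^2V^*\to V\otimes V^*$ sends $p^2\otimes\varphi^2$ to
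$\varphi(p)\,p\otimes\varphi$, and it is surjective. Let $W$ be its kernel, and let
$\pr:S^2V\otimes S^2V^*\to W$ be the $\GL(V)$-equivariant projection. We let $\GL(V)$
act on $W$ by the natural action multiplied by $\det^d$. This action factors
through $G$.

If $p_1,\ldots,p_n$ is a basis of $V$ with dual basis $p_1^*,\ldots,p_n^*$, put
\begin{equation}\label{eq:Phi}
\Phi(p_1,\ldots,p_n)=[p_1,\ldots,p_n]^{d}\ \sum_{i=1}^n p_i^2\otimes(p_i^*)^2 .
\end{equation}
By Cramer's rule, $\Phi$ is the product of $[p_1,\ldots,p_n]^{d-2}$ by a polynomial
map which is quadratic in each $p_i$. It is symmetric because $d$ is even. Hence there
is a unique symmetric $n$-linear map $\tilde c:S^{\times n}\to W$ such that
$$\tilde c\,(p_1^d,\ldots,p_n^d)=\pr\Phi(p_1,\ldots,p_n).$$

\begin{definition}
We define $c:S\to W$ by $c(F)=\tilde c\,(F,\ldots,F)$. We denote its differential at
$F$ by $Dc_F$, so that $Dc_F(f)=n\,\tilde c\,(f,F,\ldots,F)$.
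\end{definition}

The map $c$ is $G$-equivariant. The first factor of \eqref{eq:Phi} is the symbolic
expression of Cayley's invariant of degree $n$ (see \cite[Sec.~3]{BI}), and $c(F)$ is
obtained by contracting $F$ with the gradient of this invariant along $d-2$ indices.

\begin{lemma}\label{lem:free}
The group $\PGL(V)$ acts generically freely on $\PP(W)$.
\end{lemma}
\begin{proof}
Here we may forget the character $\det^d$. Let $T\subset\PGL(V)$ be the diagonal
torus, $N$ its normalizer and $\mathfrak g$ the Lie algebra of $\PGL(V)$. Comparing
the zero weight spaces of $S^2V\otimes S^2V^*$ and $V\otimes V^*$, we see that $W^T$ is
the permutation representation of $N/T=\mathfrak S_n$ on two-element subsets. Let
$w_0\neq0$ be an $N$-invariant vector in it.

In an affine $\PGL(V)$-variety, the orbit of a point fixed by $T$ is closed
\cite{Lun75}. So some non-constant homogeneous invariant does not vanish at $w_0$, and
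the orbit of $[w_0]$ is closed in the affine open subset of $\PP(W)$ that this
invariant defines. The stabilizer of $[w_0]$ is a proper subgroup containing $N$. Since
$N$ permutes the roots transitively, the identity component of this stabilizer is $T$,
and the stabilizer is $N$.

By the slice theorem \cite{Lun73}, it is enough to show that $N$ acts generically
freely on $W/(\CC w_0+\mathfrak gw_0)$. The zero weight space $W^T/\CC w_0$ of this
module is a faithful representation of $\mathfrak S_n$, so a general stabilizer lies in
$T$. The module also has the weights
$2\varepsilon_a-\varepsilon_b-\varepsilon_{b'}$ with $a,b,b'$ distinct. Their
differences include all the roots, because $n\geq4$. So a general stabilizer is trivial.
\end{proof}

\subsection{Binary forms with vanishing transvectants}\label{sec:binary}

Write $d-8=2s$, so that $s\geq42$. By the Clebsch--Gordan formula,
$$S^2(S^{2s}M)=\bigoplus_{j=0}^sS^{4j}M$$
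as $\SL(M)$-modules. For $h\in S^{2s}M$, the component of $h\otimes h$ in $S^{4j}M$ is
the transvectant $(h,h)_{2s-2j}$.

\begin{lemma}\label{lem:h}
There is a non-zero binary form $h\in S^{2s}M$ such that the line $\CC h$ is stable
under $\widetilde\Gamma$ and
$$(h,h)_{2s-2j}=0\qquad\text{for }0\leq j\leq5 .$$
\end{lemma}
\begin{proof}
Let $P$ be the space of forms of degree $2s$ which are symmetric polynomials in $x^2$
and $y^2$. Its dimension is $\lfloor s/2\rfloor+1\geq22$. The two substitutions
\eqref{eq:gamma} act on $P$ by $(-1)^s$ and by $1$. So for $h\in P$, the transvectant
$(h,h)_{2s-2j}$ is a $\widetilde\Gamma$-invariant form of degree $4j$. Such forms are
again symmetric polynomials in $x^2$ and $y^2$, and they make up a space of dimension
$j+1$. The conditions of the lemma therefore amount to $1+2+\cdots+6=21$ homogeneous
quadratic equations on $P$. They have a non-zero common solution over $\CC$.
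\end{proof}

We fix such a form $h$, view it as an element of $S^{d-8}V$, and put
$$\Lambda=h\cdot S^8V\subset S .$$
This subspace is stable under $\Gamma$. In particular $g\Lambda$ only depends on the
class of $g$ in $G/\Gamma$.

\begin{proposition}\label{prop:affine}
For all $g\in G$, $F\in S$ and $f\in g\Lambda$, we have $c(F+f)=c(F)+Dc_F(f)$.
\end{proposition}
\begin{proof}
By equivariance we may take $g=1$. Since the $d$-th powers span $S$, it is enough to
prove that $\tilde c\,(f,f',p_3^d,\ldots,p_n^d)=0$ for all $f,f'\in\Lambda$ and all
$p_3,\ldots,p_n\in V$.

For an alternating bilinear form $\beta$ on $V$ and $q,q'\in S^2V^*$, let
$\langle\ ,\ \rangle_{\beta,q,q'}$ be the bilinear form on $S$ defined by
$$\langle p_1^d,p_2^d\rangle_{\beta,q,q'}=\beta(p_1,p_2)^{d-2}\,q(p_1)\,q'(p_2).$$
By \eqref{eq:Phi}, each coordinate of $\tilde c\,(\cdot,\cdot,p_3^d,\ldots,p_n^d)$ is a
sum of such forms, with $\beta=[\cdot,\cdot,p_3,\ldots,p_n]$. We show that all of them
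vanish on $\Lambda\times\Lambda$.

They depend polynomially on $\beta$, so we may assume that $\beta$ is non-degenerate on
$M$. Then $V=M\oplus M^\perp$. For the rest of this proof, let $\SL(M)$ act on $V$
through the first summand of this decomposition. This action preserves $\beta$, so the
multilinear form
$$(h_1,h_2,u,u',q,q')\longmapsto\langle h_1u,h_2u'\rangle_{\beta,q,q'}$$
is $\SL(M)$-invariant. It defines an equivariant linear map
$$S^{2s}M\otimes S^{2s}M\longrightarrow
\big(S^8V\otimes S^8V\otimes S^2V^*\otimes S^2V^*\big)^* .$$
The weights of the target are at most $8+8+2+2=20$. So this map kills the summands
$S^kM$ with $k>20$, and by Lemma~\ref{lem:h} it kills $h\otimes h$.
\end{proof}

\begin{remark}
The proposition also holds with $x^{d-8}$ in place of $h$. The point of
Lemma~\ref{lem:h} is the symmetry under $\Gamma$, which will allow us to choose
$g\Lambda$ rationally in terms of the moduli.
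\end{remark}

\subsection{The differential at a sum of $n+1$ powers}\label{sec:differential}

Let $e_1,\ldots,e_n$ be the standard basis of $V$, let $e_0=-(e_1+\cdots+e_n)$, and put
$$F_0=e_0^d+e_1^d+\cdots+e_n^d .$$
For $0\leq a,b\leq n$, define $\varphi_{ab}\in V^*$ by
$\varphi_{ab}(e_i)=\delta_{ai}-\delta_{bi}$. For fixed $b$, the family
$(\varphi_{ib})_{i\neq b}$ is the dual basis of $(e_i)_{i\neq b}$, and
$\varphi_{ij}=\varphi_{ib}-\varphi_{jb}$. We shall use twice the fact that a quadratic
form which vanishes on the vectors of a basis and on their differences is zero.

For $a\neq b$ and $p\in V$, put
$$\psi_{abi}(p)=\varphi_{ab}(p)\,\varphi_{ib}-\varphi_{ib}(p)\,\varphi_{ab},\qquad
Q_{ab}(p)=p^2\otimes\varphi_{ab}^2+\sum_{i\neq a,b}e_i^2\otimes\psi_{abi}(p)^2 .$$
The vectors $p$ and $e_i$, $i\neq a,b$, have determinant $\pm\varphi_{ab}(p)$. When it is
non-zero, their dual basis consists of $\varphi_{ab}/\varphi_{ab}(p)$ and the
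$\psi_{abi}(p)/\varphi_{ab}(p)$. Hence
\begin{equation}\label{eq:Qab}
\Phi\big(p,(e_i)_{i\neq a,b}\big)=\varphi_{ab}(p)^{d-2}\,Q_{ab}(p).
\end{equation}
In particular $Q_{ab}=Q_{ba}$.

\begin{lemma}\label{lem:span}
The elements $\pr Q_{ab}(p)$, for $a\neq b$ and $p\in V$, span $W$.
\end{lemma}
\begin{proof}
Let $\omega_0$ be a linear form on $W$ which kills them. We view $\omega=\omega_0\circ\pr$
as a biquadratic function $\omega(p,\varphi)$ on $V\times V^*$. For all $a\neq b$ and all
$p$, it satisfies
\begin{equation}\label{eq:omega}
\omega(p,\varphi_{ab})+\sum_{i\neq a,b}\omega\big(e_i,\psi_{abi}(p)\big)=0 .
\end{equation}

Take first $p=e_j$ with $j\neq a,b$. Then $\psi_{abi}(p)=-\delta_{ij}\varphi_{ab}$, and
\eqref{eq:omega} reads $2\,\omega(e_j,\varphi_{ab})=0$. So the quadratic form
$\omega(e_j,\cdot)$ vanishes on the hyperplane $\{\varphi:\varphi(e_j)=0\}$. For each
$j\in\{0,\ldots,n\}$ there is thus a vector $v_j\in V$ with
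$$\omega(e_j,\varphi)=\varphi(e_j)\,\varphi(v_j).$$

Take next $p=e_a$. Then $\psi_{abi}(p)=\varphi_{ib}$, and \eqref{eq:omega} reads
\begin{equation}\label{eq:trace}
\sum_{i=0}^n\varphi_{ib}(v_i)=0\qquad\text{for all }b .
\end{equation}
Subtracting the relations for $b$ and $b'$ gives $\varphi_{b'b}(v_0+\cdots+v_n)=0$. Hence
$v_0+\cdots+v_n=0$, and there is an endomorphism $\xi$ of $V$ such that $\xi e_i=v_i$ for
all $i$. By \eqref{eq:trace}, $\tr\xi=0$.

Let $\omega_\xi(p,\varphi)=\varphi(p)\,\varphi(\xi p)$. By \eqref{eq:Phi} and
\eqref{eq:Qab}, its value on $Q_{ab}(p)$ is $\varphi_{ab}(p)^2\tr\xi=0$. So
$\omega'=\omega-\omega_\xi$ satisfies \eqref{eq:omega}, and $\omega'(e_i,\cdot)=0$ for all
$i$. It follows that $\omega'(p,\varphi_{ab})=0$ for all $p$, $a$ and $b$, whence
$\omega'=0$. Thus $\omega=\omega_\xi$ factors through the contraction. It vanishes on $W$,
which means that $\omega_0=0$.
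\end{proof}

\begin{proposition}\label{prop:surjective}
There is an element $g\in G$ such that $Dc_{F_0}(g\Lambda)=W$. Moreover,
$\dim\Lambda\geq\dim W+n^2$.
\end{proposition}
\begin{proof}
The map $\Phi$ vanishes when two of its arguments are equal, so \eqref{eq:Qab} gives
$$Dc_{F_0}(p^d)=n!\sum_{a<b}\varphi_{ab}(p)^{d-2}\,\pr Q_{ab}(p).$$
Let $\rho_{ab}:S\to S^2V$ be the linear map such that
$\rho_{ab}(p^d)=\varphi_{ab}(p)^{d-2}p^2$, and view the quadratic map $Q_{ab}$ as a linear
map on $S^2V$. Then
\begin{equation}\label{eq:factor}
Dc_{F_0}=n!\sum_{a<b}\pr\circ\,Q_{ab}\circ\rho_{ab}.
\end{equation}
Up to a constant, $\rho_{ab}(f)$ is the Hessian of $f$ at $\varphi_{ab}$. By Euler's formula,
it amounts to the $2$-jet of $f$ at the point $[\varphi_{ab}]\in\PP(V^*)$.

Choose $z\in V$ such that $\varphi_{ab}(z)\neq0$ for all $a\neq b$, and let
$\Lambda_0=z^{d-8}\cdot S^8V$. The quadratic form $e_ae_b$ is non-zero at $\varphi_{ab}$, and
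it vanishes at $\varphi_{ij}$ when $\{i,j\}\neq\{a,b\}$. So the forms
$$z^{d-8}\,(e_ae_b)^3\,u\in\Lambda_0,\qquad u\in S^2V,$$
have zero $2$-jet at these other points and arbitrary $2$-jet at $[\varphi_{ab}]$. Hence
$(\rho_{ab})_{a<b}$ maps $\Lambda_0$ onto $\bigoplus_{a<b}S^2V$. This shows that
$$\dim\Lambda=\dim\Lambda_0\geq\binom{n+1}{2}^2=\dim W+n^2 .$$
By \eqref{eq:factor} and Lemma~\ref{lem:span}, it also shows that $Dc_{F_0}(\Lambda_0)=W$.

The condition $Dc_{F_0}(h'\cdot S^8V)=W$ is open on $[h']\in\PP(S^{d-8}V)$, and it holds at
$[z^{d-8}]$. This point lies in the closure of the $\GL(V)$-orbit of $[h]$. Indeed, complete
$z$ to a basis, move $h$ so that its coefficient of $z^{d-8}$ is non-zero, and scale the other
basis vectors to zero. So the condition holds for some translate of $h$.
\end{proof}

\section{Rationality of the moduli space}\label{sec:rationality}

\subsection{Enlarging the base}

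We cannot use $W$ itself as the base of our fibration. The scalars in $\mu_{nd}$ act trivially
on it, so it does not define a $G$-torsor. To correct this, we record $n$ coefficients of $F$
in addition to $c(F)$.

Let $\ff$ be the variety of \emph{frames}, that is, of unordered decompositions
$V=L_1\oplus\cdots\oplus L_n$ into lines. It is homogeneous under $\PGL(V)$. Taking eigenspaces
gives a dominant equivariant rational map $\End(V)\dashrightarrow\ff$, so all twists of $\ff$
are unirational. By Lemmas~\ref{lem:free} and~\ref{lem:values}, there is an equivariant rational
map $\PP(W)\dashrightarrow\ff$.

Choose a dense invariant open subset of $\PP(W)$ on which this map is defined and $\PGL(V)$ acts
freely, and let $W^\circ\subset W$ be its preimage. Each $w\in W^\circ$ thus comes with a frame
$\{L_1,\ldots,L_n\}$, and every frame occurs by homogeneity. Put
$$B_w=S^dL_1\oplus\cdots\oplus S^dL_n,$$
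and let $\pi_w:S\to B_w$ be the projection which kills the other monomials in the frame. If $p_i$
spans $L_i$, then
\begin{equation}\label{eq:pi}
\pi_w(F)=\sum_{i=1}^nF(p_i^*)\,p_i^d .
\end{equation}
The spaces $B_w$ are the fibres of a $G$-vector bundle $B$ of rank $n$ over $W^\circ$, and
$$\pi:W^\circ\times S\longrightarrow B,\qquad(w,F)\longmapsto(w,\pi_w(F))$$
is an equivariant affine bundle.

The group $G$ acts generically freely on $B$. Indeed, an element of $\GL(V)$ which fixes
$w\in W^\circ$ is a scalar $t$, and it acts on $B_w$ by $t^d$.

\begin{lemma}\label{lem:general}
The set $\Omega$ of triples $(w,F,g\Gamma)\in W^\circ\times S\times G/\Gamma$ for which
$$(Dc_F,\pi_w):g\Lambda\longrightarrow W\oplus B_w$$
is surjective is open and non-empty.
\end{lemma}
\begin{proof}
Openness is clear. Take $F=F_0$, and take $g$ as in Proposition~\ref{prop:surjective}. The kernel
of $Dc_{F_0}$ on $g\Lambda$ is a space of forms of dimension at least $n^2$. So $n$ general points
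of $V^*$ impose independent conditions on it, and they form a basis of $V^*$. Choose $w$ whose frame
is spanned by the dual basis. By \eqref{eq:pi}, $\pi_w$ maps this kernel onto $B_w$, and so
$(w,F_0,g\Gamma)\in\Omega$.
\end{proof}

\subsection{A tower of affine bundles}

\begin{proposition}\label{prop:tower}
The equivariant rational map
$$S\dashrightarrow B,\qquad F\longmapsto\big(c(F),\pi_{c(F)}(F)\big)$$
is well defined and dominant, and $\CC(S)^G$ is purely transcendental over $\CC(B)^G$.
\end{proposition}
\begin{proof}
The map $\pi$ is open, so the image of $\Omega$ in $B\times G/\Gamma$ is a non-empty open set. By
Lemmas~\ref{lem:homogeneous} and~\ref{lem:values}, there is an equivariant rational map
$\sigma:B\dashrightarrow G/\Gamma$ whose graph meets it. In other words, there is a pair $(w_1,F_1)$
such that $\sigma$ is defined at $b_1=\pi(w_1,F_1)$ and $(w_1,F_1,\sigma(b_1))\in\Omega$.

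For a point $b\in B$ above $w$ at which $\sigma$ is defined, put
$$\Lambda_b=\sigma(b)\Lambda,\qquad\Lambda_b'=\Lambda_b\cap\ker\pi_w .$$
Let $B^\circ$ be the invariant open set on which $\sigma$ is defined and $\pi_w(\Lambda_b)=B_w$. It
contains $b_1$, and the spaces $\Lambda'_b$ form a $G$-vector bundle $\Lambda'$ over it. This bundle
acts by translations on the fibres of $\pi$. The quotient
$$E=\pi^{-1}(B^\circ)/\Lambda'$$
is an equivariant affine bundle over $B^\circ$. A point of $E$ above $b$ is a coset $F+\Lambda'_b$
with $\pi(w,F)=b$.

By Proposition~\ref{prop:affine}, the restriction of $c$ to such a coset is an affine map, with linear
part $Dc_F|_{\Lambda'_b}$. Let $E^\circ\subset E$ be the invariant open set on which this linear part
is onto $W$. It contains the class of $(w_1,F_1)$ by the definition of $\Omega$, so it is dense in $E$.
Consider
$$Z=\big\{(w,F)\in\pi^{-1}(B^\circ)\ :\ \text{the class of $(w,F)$ lies in $E^\circ$, and }c(F)=w\big\}.$$
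Above each point of $E^\circ$, the condition $c(F)=w$ is a system of affine equations of maximal rank.
Hence $Z\to E^\circ$ is an equivariant affine bundle, and in particular $Z$ is not empty.

On the other hand, $Z$ is an open subset of the graph of $c$, and this graph is isomorphic to $S$. So
$S$ is equivariantly birational to $Z$, and the map of the statement is the composite
$Z\to E^\circ\to B$. We conclude by applying Lemma~\ref{lem:noname} twice.
\end{proof}

\begin{theorem}\label{th:main}
Let $n\geq6$ and $d\geq92$ be such that $n\equiv2\pmod4$ and $\gcd(d,n)=2$, and put
$N=\binom{n+d-1}{d}-n^2$. Then $G$ acts generically freely on $S$, and
$$\CC(\Hyp_{d,n})=\CC(t_1,\ldots,t_N)$$
for algebraically independent invariants $t_i$. They can be chosen so that $A_{\tau_S}$ is Brauer
equivalent to $(t_1,t_2)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:tower}, the action on $S$ is generically free, $\tau_S$ is obtained from
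$\tau_B$ by extension of scalars, and
$$\Hyp_{d,n}\sim B/G\times\Af^r,\qquad r=\dim S-\dim W-n .$$
We have $\dim S-\dim\Lambda=\dim S^dV-\dim S^8V\geq n+3$. With Proposition~\ref{prop:surjective}, this
gives $r\geq n^2+3$. The result now follows from Proposition~\ref{prop:stable}.
\end{proof}

\section{Field of definition}\label{sec:definition}

The field $K=\CC(\Hyp_{d,n})$ is the field of moduli of the generic hypersurface. We say that this
hypersurface \emph{has an equation} over an extension $L$ of $K$ if some form with coefficients in $L$
lies above the generic point of $\Hyp_{d,n}$. For binary forms of even degree, Mestre showed that the
existence of an equation is governed by a conic whose coefficients are invariants \cite{Mes}. In our
setting, Theorem~\ref{th:main} puts the corresponding conic in normal form.

\begin{proposition}
In the coordinates of Theorem~\ref{th:main}, the generic hypersurface has an equation over $L$ if and
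only if the conic
$$t_1X^2+t_2Y^2=Z^2$$
has an $L$-rational point. In particular it has an equation over $K(\sqrt{t_1})$, which is again a
rational function field, and it has none over $K$.
\end{proposition}
\begin{proof}
An equation over $L$ is an $L$-point of the torsor $\tau_S$. By Lemma~\ref{lem:torsor}, such a point
exists if and only if $L$ splits $A_{\tau_S}$, that is, if and only if $L$ splits $(t_1,t_2)$. This
symbol is non-trivial over $\CC(t_1,\ldots,t_N)$, since its residue along $t_1=0$ is the non-square
$t_2$.
\end{proof}

\section{Conclusion}

Theorem~\ref{th:main} leaves two questions open in the non-coprime case. The first one concerns the
degrees below $92$. This bound comes from the two dimension counts in Lemma~\ref{lem:h} and
Proposition~\ref{prop:surjective}, and we have no reason to believe that it is optimal. The second one
concerns Brauer classes of index $m\geq3$. The smallest subspaces of $V$ that can be chosen rationally
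then have dimension $m$, so $h$ would have to be a form in at least $m$ variables. The number of
equations on $h$ is no longer bounded independently of $d$, and our argument does not apply.

\end{document}
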